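\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}
\usepackage[margin=0.8in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sign}{sign}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

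\begin{document}

\title[Planelike rigidity of Gibbs states]{Planelike rigidity of Gibbs states\\ in long-range Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ising ferromagnet on $\Z^d$, $d\ge3$, with couplings $|x-y|^{-d-s}$, $s\in(0,1)$, at any positive temperature below the critical one. We prove that:
\begin{itemize}
\item seen from far away, a sample of an arbitrary Gibbs state is an entire minimizer of the fractional perimeter,
\item if this minimizer is flat and the state is pure, then the state is either a homogeneous phase or planelike, that is, its interface lies in a strip and the state increases under every lattice translation towards the positive phase,
\item there are no other pure states when $d\le7$ and $s$ is close to $1$, or when $d=3$ and $s$ is close to $0$.
\end{itemize}
No invariance of the state and no boundary condition are assumed. The result is a version of the conjecture of De Giorgi for Gibbs measures. It reduces the exclusion of curved interfaces in thermal equilibrium to the Bernstein problem for nonlocal minimal surfaces.
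\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Below its critical temperature, a ferromagnet has two homogeneous phases, with opposite magnetizations. It may also have equilibrium states in which the two phases occupy different regions of space and meet along an interface. A basic problem of statistical mechanics is to determine which interfaces can occur in this way.

For the nearest-neighbor Ising model in the plane, Aizenman and Higuchi \cite{A80,H81} proved that none can. In dimension three and higher, Dobrushin \cite{D72} constructed states with a flat interface. A second construction, due to van Beijeren \cite{vB75}, extends to long-range couplings (see the discussion in \cite{CELR18}). The translation invariant states are completely understood \cite{B06,R20}. Much is also known about the interfaces produced by particular boundary conditions, and we refer to \cite{JL26,LL26} for recent progress, and to \cite{AGP26} for height functions. By contrast, the description of \emph{all} the Gibbs states in dimension $d\ge3$ has remained open, see the introduction of \cite{R20}. The difficulty is that nothing is known in advance about the shape of the interface or about the size of its fluctuations.
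\medskip

This paper addresses the problem for couplings which decay like $|x-y|^{-d-s}$, with $s\in(0,1)$. At zero temperature, Cozzi, Dipierro and Valdinoci \cite{CDV17} constructed \emph{planelike} ground states for such interactions, extending the work of Caffarelli and de la Llave \cite{CdlL05}. They also showed that rescaled ground states converge to the nonlocal minimal surfaces of \cite{CRS10}. Further properties of ground states are obtained in \cite{DSV26}.

We ask the converse question, and we ask it at positive temperature: must every interface be planelike? For phase transitions described by an elliptic equation, this is the form of the conjecture of De Giorgi that was settled for minimizers by Savin \cite{S09}. The closest result to ours is its nonlocal version, due to Dipierro, Serra and Valdinoci \cite{DSV20}: asymptotically flat solutions of fractional Allen--Cahn equations of order less than one are one-dimensional. These proofs use barriers and continuous sliding. Neither tool is directly available for a random configuration of discrete spins.
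\medskip

Let us describe the model precisely. Throughout the paper $d\ge3$, $s\in(0,1)$ and $|\cdot|$ is the Euclidean norm. Given an inverse temperature $\beta>0$, we set
$$
J_{xy}:=\frac{\beta}{|x-y|^{d+s}}\quad\mbox{for } x\ne y\in\Z^d,\qquad J_{xx}:=0 .
$$
For a finite set $\Lambda\subset\Z^d$ and an exterior datum $\xi:\Z^d\setminus\Lambda\to[-1,1]$, let $\mu^\xi_\Lambda$ be the probability measure on $\{-1,1\}^\Lambda$ with weights proportional to
$$
\exp\Big(\sum_{\{x,y\}\subset\Lambda}J_{xy}\sigma_x\sigma_y+\sum_{x\in\Lambda,\,y\notin\Lambda}J_{xy}\sigma_x\xi_y\Big).
$$
A \emph{Gibbs state} is a probability measure on $\{-1,1\}^{\Z^d}$ whose conditional law in each finite set $\Lambda$, given the spins $\xi$ outside, is $\mu^\xi_\Lambda$. The extremal Gibbs states are called \emph{pure}, and every Gibbs state is a mixture of pure ones. The data $\xi\equiv\pm1$ yield, as $\Lambda\uparrow\Z^d$, the homogeneous phases $\mu^\pm$. We write
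$$
m=m_\beta:=\mu^+(\sigma_0),\qquad \beta_c:=\inf\{\beta: m_\beta>0\}\in(0,+\infty),
$$
and \emph{we always assume that $\beta>\beta_c$}.

We write $\mu\preceq\mu'$ if $\mu(F)\le\mu'(F)$ for every nondecreasing function $F$ of finitely many spins. For $k\in\Z^d$ we set $(\T_k\sigma)_x:=\sigma_{x+k}$, and we denote by $\T_k\mu$ the law of $\T_k\sigma$ under $\mu$.

\begin{definition}\label{planelike}
A Gibbs state $\mu$ is \emph{planelike} with direction $\omega\in S^{d-1}$ if
\begin{align}
&\mu\preceq\T_k\mu\quad\mbox{for every $k\in\Z^d$ with }\omega\cdot k>0,\label{birk}\\
&\T_k\mu\to\mu^\pm\quad\mbox{weakly, as }\omega\cdot k\to\pm\infty.\label{limits}
\end{align}
\end{definition}

Condition \eqref{birk} is a stochastic form of the Birkhoff property used in \cite{CdlL05,CDV17}. Condition \eqref{limits} confines the interface to a strip. Indeed, it implies that for every $\delta>0$ there is an $M$ such that
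$$
|\mu(\sigma_x)-m\sign(\omega\cdot x)|\le\delta\quad\mbox{for all $x\in\Z^d$ with }|\omega\cdot x|\ge M .
$$

The \emph{$s$-perimeter} of a measurable set $E\subseteq\R^d$ in an open set $\Omega$ is
$$
\Per_s(E;\Omega):=\frac12\iint_{\R^{2d}\setminus(\R^d\setminus\Omega)^2}\frac{|\chi_E(x)-\chi_E(y)|}{|x-y|^{d+s}}\,dx\,dy .
$$
We call $E$ an \emph{entire minimizer} if, in every ball $\Omega$, this quantity is finite and minimal among the sets which agree with $E$ outside $\Omega$. We say that $E$ is \emph{flat} if, up to a null set, it is a half-space, $\varnothing$ or $\R^d$. The Bernstein property in this setting is the statement
\begin{equation}\label{B}
\mbox{every entire minimizer of $\Per_s$ in $\R^d$ is flat.}
\end{equation}
By the monotonicity formula of \cite{CRS10}, it is equivalent to the flatness of minimizing cones. It was proved by Caffarelli and Valdinoci \cite{CV13} for $d\le7$ and $s$ close to $1$, and by Tsiamis \cite[Theorem~1.1]{T26} for $d=3$ and $s$ close to $0$.

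Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{B}. Then, for every $\beta>\beta_c$, each pure state other than $\mu^+$ and $\mu^-$ is planelike.

In particular, there exist $s_*,s^*\in(0,1)$ such that this conclusion holds for $3\le d\le7$ and $s\in(s^*,1)$, and for $d=3$ and $s\in(0,s_*)$.
\end{theorem}

Thus no pure state has a curved interface, a corner or two parallel interfaces, and no interface drifts away from its tangent plane, however slowly. For almost every direction, the conclusion amounts to exact one-dimensional symmetry:

\begin{corollary}\label{onedim}
Let $\mu$ be planelike with direction $\omega$, and suppose that $\omega\cdot k\ne0$ for all $k\in\Z^d\setminus\{0\}$. Then there is a weakly continuous, nondecreasing curve $(\mu_t)_{t\in\R}$ of Gibbs states such that $\T_k\mu=\mu_{\omega\cdot k}$ for all $k\in\Z^d$. In particular, $\mu(\sigma_x)=f(\omega\cdot x)$ for a continuous nondecreasing function $f$ with $f(\pm\infty)=\pm m$.
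\end{corollary}

Theorem \ref{main} is the combination of two results which hold for all $d\ge3$ and all $s\in(0,1)$. To state them, let $\XX$ be the unit ball of $L^\infty(\R^d)$ with the weak-$*$ topology, which makes it compact and metrizable. To a configuration $\sigma$ and a scale $R$ we associate $\sigma^R\in\XX$, defined by
$$
\sigma^R(y):=\sigma_x\quad\mbox{if } Ry\in x+[-1/2,1/2)^d .
$$
A \emph{blow-down} of a Gibbs state $\mu$ is a probability measure on $\XX$ which is the weak limit of the laws of $\sigma^R$ under $\mu$, along some sequence $R\to+\infty$. Blow-downs exist by compactness.

The first result carries the limit theorem of \cite{CDV17} from ground states to Gibbs states.

\begin{theorem}\label{blow}
Every blow-down of every Gibbs state is concentrated on functions of the form $m(\chi_E-\chi_{\R^d\setminus E})$, where $E$ is an entire minimizer of $\Per_s$.
\end{theorem}

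We call a blow-down \emph{flat} if the set $E$ is almost surely flat. The second result, which is the core of the paper, passes from this macroscopic information to exact information on the lattice.

\begin{theorem}\label{flat}
A pure state has a flat blow-down if and only if it is $\mu^+$, $\mu^-$ or planelike.
\end{theorem}

Let us point out what is not proved here. We do not count the planelike states with a given direction, and we make no claim about translations with $\omega\cdot k=0$. Also, \eqref{B} fails for suitable $s$ when $d=7$ and $d=8$, see \cite{P26,NP26}, and we do not decide whether pure states which are not planelike exist in these cases.
\medskip

The idea of the proof of Theorem \ref{flat} is as follows. We replace the couplings of range larger than $\lambda$ by a random external field $\Psi$, which is a noisy average of the sample at scales larger than $\lambda$. Given $\Psi$, the spins form a ferromagnet of range $\lambda$. If the sample is roughly monotone, then $\Psi$ is \emph{strictly} monotone near the interface. Since $\Psi$ is smooth, it then increases under very short translations as well. Comparing the conditional measure with its translates, we find that the sample is monotone at a much finer scale, and we repeat the argument with a smaller $\lambda$. At the last step we can afford translations by a single lattice vector. No a priori bound on the fluctuations of the interface is needed, because $\Psi$ moves together with the interface.

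The field $\Psi$ comes from the Hubbard--Stratonovich transformation, which we use as in \cite{BB19} and in the Bayesian view of stochastic localization \cite{EM22}. The comparison argument relies on the duplicated variables of Lebowitz \cite{L74} and on their cluster representation \cite{CMR98}, which is related to Sheffield's cluster swapping \cite{Sh05}. The iteration on cones of monotonicity is in the spirit of Caffarelli's proof that flat free boundaries are Lipschitz \cite{C89}.
\medskip

Section \ref{secblow} contains the proof of Theorem \ref{blow}. Section \ref{secint} develops the comparison principle for ferromagnets in a field, and Section \ref{secmon} carries out the iteration. The remaining statements are deduced in Section \ref{secend}.

\section{From Gibbs states to nonlocal minimal surfaces. Proof of Theorem \ref{blow}}\label{secblow}

\subsection{Notation and known facts}

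Unless otherwise stated, $c$ and $C$ denote positive constants which depend only on $d$, $s$ and $\beta$. Balls $B_r(x)$ are closed, and are intersected with $\Z^d$ when they index sites. We write $g(S):=\sum_{x\in S}g_x$ and $J(S,S'):=\sum_{x\in S,y\in S'}J_{xy}$. An \emph{external field} $h$ multiplies the Gibbs weights by $\exp(\sum_x h_x\sigma_x)$.

We use the following facts. The first three are classical, see \cite{FV17,G11,Gi70}.
\begin{enumerate}[(P1)]
\item (FKG) A finite ferromagnet is stochastically nondecreasing in the field and in the exterior datum, and $\mu^-\preceq\mu\preceq\mu^+$ for every Gibbs state $\mu$. If $\nu\preceq\nu'$, the two measures can be coupled so that $\sigma\le\sigma'$. Hence $|\nu(F)-\nu'(F)|\le\sum_{x\in\Lambda}(\nu'(\sigma_x)-\nu(\sigma_x))$ whenever $|F|\le1$ and $F$ depends on the spins in $\Lambda$.
\item (Griffiths, Ginibre) In a ferromagnet with nonnegative field $f$, the expectations $\langle\prod_{x\in A}\sigma_x\rangle_f$ are nonnegative and nondecreasing in the couplings and in $f$, and $\Cov(\sigma_x,\sigma_y)\ge0$. If $|f'|\le f$, then $|\langle\prod_{x\in A}\sigma_x\rangle_{f'}|\le\langle\prod_{x\in A}\sigma_x\rangle_f$.
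\item A Gibbs state is determined by its restriction to the tail $\sigma$-algebra, and it is pure if and only if this restriction is trivial. The states $\mu^\pm$ are pure and translation invariant, so their covariances vanish at infinity.
\item (Raoufi \cite[Theorem~1 and Corollary~1]{R20}) Every translation invariant Gibbs state is a convex combination of $\mu^+$ and $\mu^-$. The function $\beta\mapsto m_\beta$ is continuous on $(\beta_c,+\infty)$.
\end{enumerate}

Fix a smooth radial function $\varphi$ with unit integral, positive in $\{|x|<1/2\}$ and zero elsewhere. Let $\rho:=\varphi*\varphi$ and $\rho_r:=r^{-d}\rho(\cdot/r)$. The \emph{averages} of a configuration $\sigma$ are the functions
$$
u_r(z):=\sum_{x\in\Z^d}\rho_r(z-x)\,\sigma_x,\qquad z\in\R^d .
$$
For $r\ge\ell\ge1$ we have $|\sum_x\rho_\ell(z-x)-1|\le C/\ell$, and
\begin{equation}\label{smooth}
|\nabla^iu_r|\le Cr^{-i}\quad(i=0,1,2),\qquad |\nabla^i(u_r-\rho_r*u_\ell)|\le C\ell\, r^{-1-i}\quad(i=0,1).
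\end{equation}
By scaling, there is $c_*>0$ such that $\beta|x|^{-d-s}=c_*\int_0^\infty\rho_r(x)r^{-1-s}\,dr$. We split the couplings at a scale $\lambda>0$ by setting
$$
J^\lambda(x):=c_*\int_\lambda^\infty\rho_r(x)\,\frac{dr}{r^{1+s}},\qquad I^\lambda_{xy}:=J_{xy}-J^\lambda(x-y)\quad(x\ne y),\qquad I^\lambda_{xx}:=0 .
$$
The function $J^\lambda=\lambda^{-d-s}J^1(\cdot/\lambda)$ is smooth, bounded and positive definite. Moreover,
\begin{equation}\label{moment}
0\le I^\lambda_{xy}\le J_{xy},\qquad I^\lambda_{xy}=0\ \mbox{ if }|x-y|\ge\lambda,\qquad\sum_yI^\lambda_{xy}|x-y|\le C\lambda^{1-s}.
\end{equation}

\subsection{Energy estimates}

\begin{lemma}\label{press}
Let $\Lambda$ be the set of sites of a cube of side $L\ge1$. Let $0\le A_{xy}=A_{yx}\le J_{xy}$ and $X:=\sum_{\{x,y\}\subset\Lambda}A_{xy}\sigma_x\sigma_y$. Let $\tilde\mu$ be obtained from $\mu^+_\Lambda$ by replacing $J$ with $J-A$ on the pairs contained in $\Lambda$. Then, for every exterior datum $\xi$,
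$$
\log\mu^\xi_\Lambda(e^{-X})\le CL^{d-s}-\tilde\mu(X).
$$
\end{lemma}

\begin{proof}
The quantity $\mu^\xi_\Lambda(e^{-X})$ is a ratio of two partition functions. Replacing $\xi$ with $+1$ changes the logarithm of each by at most $2J(\Lambda,\Z^d\setminus\Lambda)\le CL^{d-s}$. Finally, $\mu^+_\Lambda(e^{-X})=1/\tilde\mu(e^X)\le e^{-\tilde\mu(X)}$ by Jensen's inequality.
\end{proof}

As a consequence, intermediate magnetizations are rare, whatever the exterior datum.

\begin{lemma}\label{pure}
Let $0<\beta_1<\beta_2$ and $\delta>0$. Let $Q$ be a cube of side $L$, let $\Lambda:=Q\cap\Z^d$, and let $w:\R^d\to[0,1]$ be measurable, with $B_\ell(z)\subset Q$ whenever $w(z)>0$. If $\ell$ is large in dependence of $\delta$, then at inverse temperature $\beta_2$, for every $\xi$,
$$
\mu^\xi_\Lambda\Big(\int wu_\ell^2\le(m_{\beta_1}^2-\delta)\int w\Big)\le\exp\Big(CL^{d-s}-c\,\delta\,\ell^{-s}\int w\Big),
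$$
where $c$ and $C$ may also depend on $\beta_1$ and $\beta_2$.
\end{lemma}

\begin{proof}
For $x\ne y$ let $A_{xy}:=a\ell^{-s}\int w(z)\rho_\ell(z-x)\rho_\ell(z-y)\,dz$. This is at most $Ca\ell^{-d-s}$ and vanishes for $|x-y|\ge2\ell$. So $A_{xy}\le(\beta_2-\beta_1)|x-y|^{-d-s}$ for a small constant $a>0$. Up to an additive constant, $X=\frac a2\ell^{-s}\int wu_\ell^2$. By (P2) we have $\tilde\mu(\sigma_x\sigma_y)\ge m_{\beta_1}^2$, hence $\tilde\mu(u_\ell(z)^2)\ge m_{\beta_1}^2-\delta/2$ for large $\ell$. The claim follows from Lemma \ref{press} and Markov's inequality.
\end{proof}

Next we show that removing the couplings of macroscopic range does not lower the magnetization of the positive phase.

\begin{lemma}\label{local}
Fix $\eps\in(0,1)$. Let $\Lambda:=\Z^d\cap[-R,R]^d$, and let $\tilde\mu$ be as in Lemma \ref{press} with $A_{xy}=J^{\eps R}(x-y)$ for $x\ne y$. Then every weak-$*$ limit, as $R\to+\infty$, of the functions $y\mapsto\tilde\mu(\sigma^R(y))$ is at least $m$ almost everywhere in $[-1,1]^d$.
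\end{lemma}

\begin{proof}
Fix $\beta_c<\beta_1<\beta_2<\beta$ and $\delta\in(0,m_{\beta_1}^2)$. Let $Q\subset[-R,R]^d$ be a cube of side $\kappa R$. If $\kappa$ is small in dependence of $\eps$ and $\beta_2$, then $I^{\eps R}_{xy}\ge\beta_2|x-y|^{-d-s}$ for distinct sites of $Q$. Let $\mu^0$ be the measure in $Q$ at inverse temperature $\beta_2$ with datum $\xi=0$. Let $\ell:=\kappa'R$ with $\kappa'\ll\kappa$, and let $Q'$ be the concentric cube of side $(\kappa-2\kappa')R$.

Take $z\in Q'$ and write $u:=u_\ell(z)$. In $\tilde\mu$, the exterior datum acts as a field of size at least $cR^{-s}$ at each site. This field is larger than $t\rho_\ell(z-\cdot)$ for $t:=c'R^{-s}\ell^d$, and $t\to+\infty$ with $R$. By (P2) and the symmetry of $\mu^0$,
$$
\tilde\mu(u)\ge\frac{\mu^0(ue^{tu})}{\mu^0(e^{tu})}=\frac{\mu^0\big(|u|\tanh(t|u|)\cosh(t|u|)\big)}{\mu^0\big(\cosh(t|u|)\big)}\ge\mu^0\big(|u|\tanh(t|u|)\big)\ge\mu^0(|u|)-\frac1t .
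$$
In the third step we used that two increasing functions of $|u|$ are positively correlated.

By (P2) and (P3), $\mu^0(u^4)\le\mu^+(u^4)=m^4+o(1)$. By Lemma \ref{pure} with $w=\chi_{Q'}$, if $\kappa'/\kappa$ is small, the average over $z\in Q'$ of $\mu^0(u^2)$ is at least $m_{\beta_1}^2-\delta-o(1)$. By H\"older's inequality $\|u\|_2^2\le\|u\|_1^{2/3}\|u\|_4^{4/3}$, the average of $\mu^0(|u|)$ is then at least $(m_{\beta_1}^2-\delta)^{3/2}m^{-2}-o(1)$. On the other hand, $\int_{Q'}\tilde\mu(u_\ell(z))\,dz\le\sum_{x\in Q}\tilde\mu(\sigma_x)$.

We let $R\to+\infty$, then $\kappa'\to0$ and $\delta\to0$. The weak-$*$ limit has average at least $m_{\beta_1}^3/m^2$ on every small cube, so it satisfies this bound almost everywhere. We conclude by letting $\beta_1\uparrow\beta$ and using (P4).
\end{proof}

\subsection{Completion of the proof of Theorem \ref{blow}}

Let $P$ be a blow-down of a Gibbs state $\mu$, and let $v$ have law $P$. We use that $v\mapsto\iint k(x,y)v(x)v(y)\,dx\,dy$ is continuous on $\XX$ for every $k\in L^1(\R^{2d})$, as one sees by approximating $k$ with sums of products.

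Under $\mu^\pm$, the functions $\sigma^R$ converge in probability to $\pm m$, by (P3). Hence (P1) gives $|v|\le m$ almost surely.

Let $\Lambda$, $A$ and $\tilde\mu$ be as in Lemma \ref{local}. By Jensen's inequality, Lemma \ref{press} and (P2),
$$
\mu(X)\ge\tilde\mu(X)-CR^{d-s}\ge\sum_{\{x,y\}\subset\Lambda}J^{\eps R}(x-y)\,\tilde\mu(\sigma_x)\tilde\mu(\sigma_y)-CR^{d-s}.
$$
We divide by $R^{d-s}$ and pass to the limit with Lemma \ref{local}. With $Q_1:=[-1,1]^d$, we obtain
$$
\E_P\iint_{Q_1\times Q_1}J^\eps(x-y)\big(m^2-v(x)v(y)\big)\,dx\,dy\le C,
$$
where $C$ does not depend on $\eps$. By monotone convergence, almost surely
$$
\iint_{Q_1\times Q_1}\frac{m^2-v(x)v(y)}{|x-y|^{d+s}}\,dx\,dy<+\infty .
$$
The numerator is at least $m(m-|v(x)|)$, and the kernel is not integrable in $y$. So $|v|=m$ almost everywhere in $Q_1$. The same applies to $v(L\,\cdot)$ for every $L$, since its law is again a blow-down. Therefore $v=m(\chi_E-\chi_{\R^d\setminus E})$, where $E$ has finite $s$-perimeter in every ball.

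To prove minimality, let $S$ be a bounded smooth open set. Put $S_R:=RS\cap\Z^d$ and $Y:=\sum_{x\in S_R,\,y\notin S_R}J_{xy}\sigma_x\sigma_y$. Reversing the spins of $S_R$ multiplies the Gibbs weight by $e^{-2Y}$. Thus $\mu(e^{-2Y})=1$, and $\mu(Y\le-\delta R^{d-s})\to0$ for every $\delta>0$. The pairs at distance less than $\eps R$ contribute at most $C_S\,\eps^{1-s}R^{d-s}$ to $Y$, and the other pairs form a Riemann sum. It follows that, almost surely,
\begin{equation}\label{flip}
\int_S\int_{\R^d\setminus S}\frac{v(x)v(y)}{|x-y|^{d+s}}\,dy\,dx\ge0 .
\end{equation}
Since $L^1(\R^{2d})$ is separable, \eqref{flip} holds almost surely for all such $S$ at once.

Every bounded set of finite $s$-perimeter is an $L^1$-limit of bounded smooth open sets whose $s$-perimeters converge (see \cite{Lo18}, and also \cite[Appendix~A]{CDV17}). By Scheff\'e's lemma, the corresponding kernels in \eqref{flip} converge in $L^1(\R^{2d})$. So \eqref{flip} holds for $S:=E\triangle F$, where $F$ is any competitor for $E$ with finite $s$-perimeter in a ball $\Omega$. For this choice, the left-hand side of \eqref{flip} equals $m^2(\Per_s(F;\Omega)-\Per_s(E;\Omega))$. Hence $E$ is an entire minimizer. \qed

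\section{Interlude. A comparison principle for ferromagnets in a field}\label{secint}

In this section we compare two ferromagnets of range $\lambda$ whose fields are ordered only in part of the space. It is essential that the estimates depend on $\lambda$ in a scale invariant way.

\subsection{A bound on the response to a perturbation}

The following lemma is a variant of the argument of Lebowitz \cite{L74} for the GHS inequality. It allows perturbations which reverse the sign of the field.

\begin{lemma}\label{resp}
Consider a ferromagnet with arbitrary couplings $I_{xy}\ge0$ on a finite set $V$. For all fields $h,g\ge0$,
\begin{equation}\label{resp1}
\sum_{x\in V}h_x\big(\langle\sigma_x\rangle_{h+g}-\langle\sigma_x\rangle_{h-g}\big)\le2g(V).
\end{equation}
In particular, for every $y\in V$,
\begin{equation}\label{resp2}
\sum_{x\in V}h_x\Cov_h(\sigma_x,\sigma_y)\le1 .
\end{equation}
\end{lemma}

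\begin{proof}
We first show that
\begin{equation}\label{covcomp}
\Cov_f(\sigma_x,\sigma_y)\le\Cov_{f'}(\sigma_x,\sigma_y)\quad\mbox{whenever }|f'|\le f .
\end{equation}
For $A\subseteq V$, let $Z_A(f)$ and $\langle\cdot\rangle_{A,f}$ refer to the ferromagnet on $A$ with couplings $2I$ and field $2f$. Take two independent samples of the original model with field $f$. The set $A$ where they agree has law $\pi_f(A)\propto Z_A(f)Z_{V\setminus A}(0)$. Given $A$, their half-difference on $V\setminus A$ has law $\langle\cdot\rangle_{V\setminus A,0}$. Therefore
$$
\Cov_f(\sigma_x,\sigma_y)=2\pi_f(\phi),\qquad\phi(A):=\mathbf 1_{\{x,y\notin A\}}\langle\sigma_x\sigma_y\rangle_{V\setminus A,0},
$$
and $\phi$ is nonincreasing in $A$ by (P2). For $z\notin A$,
$$
\frac{Z_{A\cup\{z\}}(f)}{Z_A(f)}=2\Big\langle\cosh\Big(2f_z+2\sum_{z'\in A}I_{zz'}\sigma_{z'}\Big)\Big\rangle_{A,f}.
$$
We expand $\cosh$ in a power series and use (P2). For $f\ge0$, this ratio is nondecreasing in $A$, so $\pi_f$ satisfies the FKG lattice condition. The ratio also does not increase when $f$ is replaced by $f'$, so the density $\pi_{f'}/\pi_f$ is nonincreasing in $A$. The FKG inequality gives $\pi_{f'}(\phi)\ge\pi_f(\phi)$, which is \eqref{covcomp}.

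Now let $Z(f)$ be the partition function of the original model, and put
$$
\Delta(\theta):=\log Z(\theta h+g)-\log Z(\theta h-g).
$$
By \eqref{covcomp}, $\Delta$ is concave on $[0,+\infty)$. Also $\Delta(0)=0$ by symmetry, and $\Delta(1)\le2g(V)$. Hence $\Delta'(1)\le2g(V)$, which is \eqref{resp1}. To get \eqref{resp2}, take $g=t\mathbf 1_{\{y\}}$ and let $t\to0$.
\end{proof}

\subsection{The influence of the exterior datum}

From now on in this section, $\lambda\ge1$ and $I:=I^\lambda$. For a finite set $G$ and a field $\Psi$, let $\nu^\pm_{G,\Psi}$ be the measure in $G$ with couplings $I$, field $\Psi$ and exterior datum $\pm1$.

Let $\Psi\le\Psi'$ on $G$ and put $\zeta:=\Psi'-\Psi$. Take independent samples $\sigma$ of $\nu^+_{G,\Psi}$ and $\sigma'$ of $\nu^-_{G,\Psi'}$. Set $t:=(\sigma+\sigma')/2$ and $\tau:=(\sigma-\sigma')/2$, so that $t=0$ and $\tau=1$ outside $G$. The weight of the pair is
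\begin{equation}\label{weight}
\exp\Big(\sum_{\{x,y\}\cap G\ne\varnothing}2I_{xy}(t_xt_y+\tau_x\tau_y)+\sum_{x\in G}(\Psi_x+\Psi'_x)t_x-\sum_{x\in G}\zeta_x\tau_x\Big).
\end{equation}
Given the spins, we open independently each bond $\{x,y\}$ that meets $G$ and has $\tau_x\tau_y=1$, with probability $1-e^{-4I_{xy}}$. All other bonds are closed. In the joint weight of spins and bonds, the factor $e^{2I_{xy}\tau_x\tau_y}$ becomes
$$
e^{-2I_{xy}|\tau_x\tau_y|}\ \mbox{ for a closed bond},\qquad 2\sinh(2I_{xy})\,\mathbf 1_{\{\tau_x\tau_y=1\}}\ \mbox{ for an open bond}.
$$
These factors do not change when $\tau$ is reversed on a cluster of open bonds.

Let $\BB$ consist of $\Z^d\setminus G$ and of all the sites joined to it by open paths, and let $b(x):=\PP(x\in\BB)$. By the above invariance,
\begin{equation}\label{signs}
\begin{gathered}
\mbox{given $t$ and the bonds, the clusters $\Gamma\subseteq\{t=0\}\setminus\BB$ have independent signs,}\\
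\mbox{with }\PP(\tau=\pm1\mbox{ on }\Gamma)\mbox{ proportional to }e^{\mp\zeta(\Gamma)}.
\end{gathered}
\end{equation}
In particular, if $\Psi'=\Psi$, then $b(x)=\E\tau_x=\frac12\big(\nu^+_{G,\Psi}(\sigma_x)-\nu^-_{G,\Psi}(\sigma_x)\big)$.

The next lemma bounds the size of $\BB$ in a set by the flux that enters the set.

\begin{lemma}\label{flux}
Let $\kappa>0$. Suppose that either $\Psi'-\Psi\ge\kappa$ on $G$, or $\Psi'=\Psi\ge\kappa$ on $G$. Then
\begin{equation}\label{fluxineq}
\kappa\sum_{x\in S}b(x)\le2\sum_{y\notin S}b(y)\,I(y,S)\quad\mbox{for every }S\subseteq G .
\end{equation}
\end{lemma}

\begin{proof}
Let $U$ consist of $\Z^d\setminus G$ and of the sites joined to it by open paths which avoid $S$. Then $U\subseteq\BB\setminus S$. Set $V:=G\setminus U\supseteq S$ and $g_x:=I(x,U)$. It suffices to show that
\begin{equation}\label{condflux}
\kappa\,\E\big[\#(\BB\cap S)\,\big|\,U\big]\le2g(S).
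\end{equation}

We condition on $U$. For the remaining variables, this only means that $\tau=1$ on $U$ and that the bonds between $U$ and $V\setminus S$ are closed. The spins in $V$ then have the weight \eqref{weight}, restricted to the sites and pairs of $V$, multiplied by
\begin{equation}\label{extra}
\exp\Big(2\sum_{x\in S}g_x\tau_x-2\sum_{x\in V\setminus S}g_x|\tau_x|\Big).
\end{equation}

Consider the first case. Let $Z_+$ be the total weight, and let $Z_-$ be the total weight when $\tau=-1$ on $U$, that is, when the first sum in \eqref{extra} changes sign. Then $Z_-\le e^{4g(S)}Z_+$. Reversing $\tau$ on $\BB$ is a bijection between the configurations of spins and bonds counted by $Z_+$ and those counted by $Z_-$. It multiplies the weight by $e^{2\zeta(\BB\cap V)}$. Hence
$$
\E\big[e^{2\zeta(\BB\cap V)}\,\big|\,U\big]=Z_-/Z_+\le e^{4g(S)},
$$
and \eqref{condflux} follows from Jensen's inequality.

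Consider the second case. By \eqref{signs}, $\PP(x\in\BB\,|\,U)=\E[\tau_x\,|\,U]$ for $x\in V$. Since $2|\tau_x|=1-\sigma_x\sigma'_x$, the conditional law of $(\sigma,\sigma')$ is that of a ferromagnet on two copies of $V$. The field is $\Psi+g\mathbf 1_S$ on the first copy and $\Psi-g\mathbf 1_S$ on the second. Let $m^\pm_x$ be the magnetization of the same ferromagnet when the field is $\Psi\pm g\mathbf 1_S$ on both copies. By (P1), $2\E[\tau_x\,|\,U]\le m_x^+-m_x^-$. By \eqref{resp1}, applied on the two copies, $\sum_{x\in V}\Psi_x(m^+_x-m^-_x)\le2g(S)$. This gives \eqref{condflux}.
\end{proof}

\begin{lemma}\label{decay}
Suppose that \eqref{fluxineq} holds with $\kappa=\eps\lambda^{-s}$, where $\eps\in(0,1]$. Let $D(y):=\dist(y,\Z^d\setminus G)$, $a\ge2\lambda$ and $Z:=\{y\in\Z^d: a-\lambda\le D(y)\le a+2\lambda\}$. If $D(x_0)\ge a+2\lambda$, then
$$
\sum_{x\in B_\lambda(x_0)}b(x)\le\frac C\eps\sum_{y\in Z}b(y)\,e^{-c\eps|y-x_0|/\lambda}.
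$$
\end{lemma}

\begin{proof}
Let $L:=C_1\lambda/\eps$, with $C_1\ge1$ to be chosen. Define
$$
w:=e^{-|\cdot-x_0|/L},\qquad f:=w\min\{1,(D-a)_+/\lambda\}.
$$
We apply \eqref{fluxineq} to $S=\{f>\theta\}$ and integrate over $\theta>0$. This gives
$$
\eps\lambda^{-s}\sum_xf(x)b(x)\le2\sum_yb(y)\sum_xI_{xy}\big(f(x)-f(y)\big)_+ .
$$
If $|x-y|\le\lambda$, then $f(x)-f(y)\le C|x-y|\,\big(f(y)/L+w(y)\mathbf 1_Z(y)/\lambda\big)$. By \eqref{moment},
$$
\eps\sum_x f(x)b(x)\le\frac{C\eps}{C_1}\sum_yf(y)b(y)+C\sum_{y\in Z}w(y)b(y).
$$
For large $C_1$ the first term on the right is absorbed. Since $f\ge e^{-1}$ on $B_\lambda(x_0)$, the claim follows.
\end{proof}

Let $c_0\in(0,1]$ be a constant depending only on $d$, $s$ and $\beta$, whose value is fixed in \eqref{eta} below. We say that a point $x$ is \emph{$K$-polarized} if either $\Psi\ge c_0\lambda^{-s}$ throughout $B_{K\lambda}(x)$, or $\Psi\le-c_0\lambda^{-s}$ throughout $B_{K\lambda}(x)$.

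Near such a point the exterior datum is forgotten exponentially fast. For nearest-neighbor couplings in a fixed positive field, exponential mixing of this kind is proved in \cite{O20}.

\begin{corollary}\label{bulk}
Let $K\ge10$, let $x_0$ be $K$-polarized and let $U:=B_{K\lambda}(x_0)$. Then
$$
\sum_{x\in B_\lambda(x_0)}\big(\nu^+_{U,\Psi}(\sigma_x)-\nu^-_{U,\Psi}(\sigma_x)\big)\le C\lambda^de^{-cK}.
$$
\end{corollary}

\begin{proof}
By symmetry we may assume that $\Psi>0$ on $U$. We use the second case of Lemma \ref{flux}, and then Lemma \ref{decay} with $\eps=c_0$ and $a=2\lambda$. On $Z$ we have $b\le1$ and $|y-x_0|\ge(K-4)\lambda$.
\end{proof}

\subsection{The comparison principle}

Given two fields $\Psi,\Psi'$ on $\Z^d$ and $\eps\in(0,1]$, we say that a point $x$ is \emph{$(K,\eps)$-ordered} if $\Psi'-\Psi\ge\eps\lambda^{-s}$ throughout $B_{K\lambda}(x)$.

\begin{proposition}\label{comp}
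Let $\nu$ and $\nu'$ be Gibbs states for the couplings $I^\lambda$ and the fields $\Psi$ and $\Psi'$, respectively. Let $K\ge40$. Suppose that $x_0$ is $(K,\eps)$-ordered, and that every site of $B_{K\lambda/\eps}(x_0)$ is either $(K,\eps)$-ordered or $K$-polarized for $\Psi$. Then:
\begin{enumerate}[\rm(i)]
\item if $F$ is a nondecreasing function of the spins in $B_\lambda(x_0)$ and $|F|\le1$, then
$$
\nu(F)\le\nu'(F)+C\lambda^d\eps^{-d-1}e^{-cK};
$$
\item if $u_\ell$ and $u'_\ell$ are the averages of independent samples of $\nu$ and $\nu'$, with $1\le\ell\le\lambda$, then for every $\delta>0$
$$
\PP\big(u_\ell(x_0)-u'_\ell(x_0)\ge\delta\big)\le\frac C\delta\Big(\frac\lambda\ell\Big)^d\eps^{-d-1}e^{-cK}+\exp\big(-c\,\delta\,\eps\,\ell^d\lambda^{-s}\big).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G$ be the set of sites of $B_{2K\lambda/\eps}(x_0)$ at which $\Psi'-\Psi\ge\eps\lambda^{-s}$. By (P1), it is enough to prove both claims for $\nu^+_{G,\Psi}$ and $\nu^-_{G,\Psi'}$. We use the cluster representation of this pair, and we claim that
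\begin{equation}\label{bsmall}
\sum_{x\in B_\lambda(x_0)}b(x)\le C\lambda^d\eps^{-d-1}e^{-cK}.
\end{equation}

The first case of Lemma \ref{flux} allows us to apply Lemma \ref{decay} with $a=K\lambda/3$. Let $y\in Z\cap B_{K\lambda/\eps}(x_0)$. Since $D(y)<K\lambda$, the site $y$ is not $(K,\eps)$-ordered, so it is $K$-polarized. Since $D(y)>K\lambda/4$, the set $U:=B_{K\lambda/4}(y)$ is contained in $G$.

A site $x\in U\cap\BB$ is joined to $\Z^d\setminus U$ by an open path on which $\tau=1$. Given the spins, the probability of such a path is nondecreasing in $\sigma$ and nonincreasing in $\sigma'$. By (P1), its probability is therefore at most the corresponding one for the pair $\nu^+_{U,\Psi}$, $\nu^-_{U,\Psi}$. Here we used that $\Psi'\ge\Psi$ on $U$. Thus Corollary \ref{bulk} gives
$$
\sum_{x\in B_\lambda(y)}b(x)\le C\lambda^de^{-cK}.
$$
We cover $Z\cap B_{K\lambda/\eps}(x_0)$ by such balls $B_\lambda(y)$, with centers at mutual distance at least $\lambda$. On the rest of $Z$ we use $b\le1$ and $|y-x_0|\ge K\lambda/\eps$. Each of the two parts contributes at most $C(\lambda/\eps)^de^{-cK}$ to the sum in Lemma \ref{decay}. This proves \eqref{bsmall}.

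To prove (i), we condition on $t$ and on the bonds, and we suppose that $\BB$ does not meet $B_\lambda(x_0)$. By \eqref{signs} and $\zeta\ge0$, the law of $\sigma=t+\tau$ in this ball is dominated by that of $\sigma'=t-\tau$. The opposite event has probability bounded by \eqref{bsmall}, and (i) follows.

To prove (ii), write $u_\ell(x_0)-u'_\ell(x_0)=2\sum_xr_x\tau_x$, with $r_x:=\rho_\ell(x_0-x)\le C\ell^{-d}$. The contribution of $\BB$ is controlled by \eqref{bsmall} and Markov's inequality. For the other sites, let $\theta:=c\eps\ell^d\lambda^{-s}$, with $c$ so small that $\theta r\le\zeta$ on $G$. By \eqref{signs}, conditionally on $t$ and on the bonds,
$$
\E\exp\Big(\theta\sum_{x\notin\BB}r_x\tau_x\Big)=\prod_\Gamma\frac{\cosh(\zeta(\Gamma)-\theta r(\Gamma))}{\cosh\zeta(\Gamma)}\le1 .
$$
A second application of Markov's inequality completes the proof.
\end{proof}

\section{From macroscopic to microscopic monotonicity}\label{secmon}

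Fix $\omega\in S^{d-1}$ and write $\C(\alpha):=\{e\in S^{d-1}: e\cdot\omega\ge\alpha\}$. The purpose of this section is to prove the following statement.

\begin{proposition}\label{key}
Let $\mu$ be a pure state and let $P$ be one of its blow-downs. Let $\alpha\in(0,1/4]$ and $r>0$. Suppose that, with positive $P$-probability,
\begin{equation}\label{macro}
\partial_ev\ge0\ \mbox{ in the sense of distributions in $\{|x|<r\}$, for every }e\in\C(\alpha).
\end{equation}
Then $\mu\preceq\T_k\mu$ for every $k\in\Z^d$ with $\omega\cdot k\ge2\alpha|k|$.
\end{proposition}

By rescaling the sequence which defines $P$, we may assume that $r=2$. In what follows $R$ tends to infinity along this sequence, $\sigma$ is a sample of $\mu$, and $p>0$ is the $P$-probability of \eqref{macro}.

\subsection{The effective field}

Let $\Gamma_\lambda$ be a centered stationary Gaussian field on $\R^d$ with covariance $J^\lambda$, independent of $\sigma$. It has smooth sample paths, and the same law as $\lambda^{-(d+s)/2}\Gamma_1(\cdot/\lambda)$. The \emph{effective field} at scale $\lambda\ge1$ is
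\begin{equation}\label{Psi}
\Psi(z):=\sum_{x\in\Z^d}J^\lambda(z-x)\sigma_x+\Gamma_\lambda(z)=c_*\int_\lambda^\infty u_r(z)\,\frac{dr}{r^{1+s}}+\Gamma_\lambda(z).
\end{equation}
We denote by $\nu_\Psi$ the conditional law of $\sigma$ given $\Psi$.

\begin{lemma}\label{HS}
Almost surely, $\nu_\Psi$ is a Gibbs state for the couplings $I^\lambda$ and the field $\Psi|_{\Z^d}$. Moreover, for every function $F$ of finitely many spins,
\begin{equation}\label{indep}
\lim_{\lambda\to+\infty}\ \sup_{\mathcal A}\,\big|\E[F(\sigma)\mathbf 1_{\mathcal A}]-\mu(F)\,\PP(\mathcal A)\big|=0,
\end{equation}
where the supremum is taken over the events $\mathcal A$ determined by $\Psi$.
\end{lemma}

\begin{proof}
Fix a finite set $\Lambda$ and condition on the spins $\xi$ outside it. Let $\Phi:=\Psi-\sum_{y\notin\Lambda}J^\lambda(\cdot-y)\xi_y$. By the Cameron--Martin formula, the law of $\Phi$ given $\sigma$ has density
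$$
\exp\Big(\sum_{x\in\Lambda}\sigma_x\Phi(x)-\frac12\sum_{x,y\in\Lambda}J^\lambda(x-y)\sigma_x\sigma_y\Big)
$$
with respect to the law of $\Gamma_\lambda$. We multiply this by the weight of $\mu^\xi_\Lambda$. Up to a constant, the result is the weight with couplings $I^\lambda$, field $\Psi$ and datum $\xi$. Bayes' formula gives the first claim.

By the same formula, if two configurations agree outside $\Lambda$, the corresponding laws of $\Psi$ have relative entropy at most $C(\#\Lambda)^2\lambda^{-d-s}$. By Pinsker's inequality, $\PP(\mathcal A\,|\,\sigma)$ is therefore uniformly within $C(\#\Lambda)\lambda^{-(d+s)/2}$ of a $[0,1]$-valued function of the spins outside $\Lambda$. So the supremum in \eqref{indep} is at most
$$
C\|F\|_\infty(\#\Lambda)\lambda^{-(d+s)/2}+\E\big|\mu(F\,|\,\sigma|_{\Z^d\setminus\Lambda})-\mu(F)\big| .
$$
The last term tends to zero as $\Lambda\uparrow\Z^d$, because $\mu$ has a trivial tail.
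\end{proof}

\subsection{The scales of the iteration}

We fix the constants
\begin{equation}\label{eta}
\beta_1:=\frac{\beta+\beta_c}2,\qquad\eta:=\frac{m_{\beta_1}^2}6,\qquad c_0:=\min\Big\{1,\frac{c_*\eta}{4s}\Big\},\qquad N:=1000\,d .
\end{equation}
Let $K_0$ be a large number, which depends on $d$, $s$, $\beta$, $\alpha$ and $p$, but not on $R$. Set $R_0:=R$, $\alpha_0:=\alpha$ and
$$
\begin{gathered}
K_{j+1}:=K_j^{1+3/N},\qquad\lambda_j:=RK_j^{-N},\qquad T_j:=K_j\lambda_j,\qquad\ell_j:=K_j^{-9}\lambda_j,\\
R_{j+1}:=R_j-R/K_j,\qquad\alpha_{j+1}:=\alpha_j+2/K_j .
\end{gathered}
$$
At step $j$, the number $\lambda_j$ is the range of the remaining couplings, $T_j$ is the thickness of the layer that we control around the interface, and $\ell_j$ is the resolution at which we observe the spins. For large $K_0$ we have $\sum_jK_j^{-1}\le\alpha/2$, so that $R_j\ge R/2$ and $\alpha_j\le2\alpha\le1/2$. Also,
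\begin{equation}\label{ratios}
\lambda_{j+1}=K_j^{-3}\lambda_j,\qquad T_{j+1}\le K_j^{-2}T_j,\qquad\ell_j=K_j^{-6}\lambda_{j+1}=K_j^{-10}T_j .
\end{equation}
Let $n$ be the first index with $\lambda_n\le R^{1/3}$. For large $R$ we have $n\ge1$ and $\lambda_n\ge R^{1/3-3/N}\ge R^{1/4}$. Consequently,
\begin{equation}\label{large}
\lambda_j\ge K_j^{250d}\quad\mbox{for }j\le n,\qquad R^{2/(3N)}\le K_n\le R^{1/N}.
\end{equation}

Let $\Psi_j$ be the effective field at scale $\lambda_j$, built with independent noises for different $j$. We consider two families of events.

\smallskip
\noindent\emph{The event $\FF_j$}, for $1\le j\le n$, is that $|\nabla\Psi_j|\le C_2\lambda_j^{-1-s}$ in $B_{2R}$, with $C_2$ a large constant, and that for every $x\in B_{R_j}$ one of the following holds throughout $B_{T_j}(x)$:
\begin{enumerate}[\quad(F1)]
\item $\partial_e\Psi_j\ge K_j^{-4}\lambda_j^{-1-s}$ for all $e\in\C(\alpha_j)$;
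\item $\Psi_j\ge c_0\lambda_j^{-s}$;
\item $\Psi_j\le-c_0\lambda_j^{-s}$.
\end{enumerate}

\noindent\emph{The event $\Sp_j$}, for $0\le j<n$, is that for every $x\in B_{R_{j+1}}$ one of the following holds throughout $B_{T_j/4}(x)$:
\begin{enumerate}[\quad(S1)]
\item $\partial_eu_{\ell_j}\ge-\ell_j/T_j^2$ for all $e\in\C(\alpha_j)$;
\item $u_{\ell_j}\ge-\eta$;
\item $u_{\ell_j}\le\eta$.
\end{enumerate}
The event $\FF_j$ is determined by $\Psi_j$, and $\Sp_j$ is determined by $\sigma$. We show that, up to small probabilities, $\Sp_j$ implies $\FF_{j+1}$ and $\FF_j$ implies $\Sp_j$.

\subsection{From the spins to the field}

In this step an approximate monotonicity of the spins becomes a strict monotonicity of the field.

\begin{lemma}\label{StoF}
If $K_0$ is large, then $\PP(\Sp_j\setminus\FF_{j+1})\le Ce^{-cK_j}$ for $0\le j<n$.
\end{lemma}

\begin{proof}
We drop the index $j$, and we mark with a prime the quantities with index $j+1$.

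We first discard two unlikely events. The supremum of $|\Gamma_1|+|\nabla\Gamma_1|$ on a unit ball has Gaussian tails. By scaling, a union bound and \eqref{large}, outside an event of probability $Ce^{-cK}$ we have
\begin{equation}\label{noise}
|\Gamma_{\lambda'}|+\lambda'|\nabla\Gamma_{\lambda'}|\le K'(\lambda')^{-(d+s)/2}\le(K')^{-10}(\lambda')^{-s}\quad\mbox{in }B_{2R}.
\end{equation}
Together with \eqref{smooth} and \eqref{Psi}, this gives the gradient bound required in $\FF_{j+1}$.

Next, we apply Lemma \ref{pure} with $\beta_2=\beta$, $\delta=\eta$, $w=\rho_r(y-\cdot)/\max\rho_r$ and $L=4r$. If $r\ge\lambda'=K^6\ell$, it shows that $(\rho_r*u_\ell^2)(y)>5\eta$ with probability at least $1-\exp(-r^{d-s})\ge1-e^{-K}$. This quantity is Lipschitz in $(y,r)$ with constant $C/\lambda'$. A union bound over a net with $K^C$ points shows that, outside an event of probability $Ce^{-cK}$,
\begin{equation}\label{purity}
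(\rho_r*u_\ell^2)(y)\ge4\eta\quad\mbox{for all }y\in B_{2R}\mbox{ and }r\in[\lambda',T'] .
\end{equation}

We now assume $\Sp_j$, \eqref{noise} and \eqref{purity}, and we check $\FF_{j+1}$. Fix $x\in B_{R_{j+1}}$ and let $y\in B_{T'}(x)$. We distinguish three cases.

\smallskip
\emph{Case 1: $u_\ell\ge-\eta$ in $B_{2T'}(x)$.} Since $u_\ell\le2$, in this ball we have $(u_\ell+\eta)(2-u_\ell)\ge0$, that is, $(2-\eta)u_\ell\ge u_\ell^2-2\eta$. By \eqref{purity} and \eqref{smooth}, $u_r(y)\ge\eta-CK^{-6}\ge\eta/2$ for $r\in[\lambda',T']$. Hence \eqref{Psi} and \eqref{noise} give
$$
\Psi'(y)\ge\Big(\frac{c_*\eta}{2s}-C(K')^{-s}-(K')^{-10}\Big)(\lambda')^{-s}\ge c_0(\lambda')^{-s}.
$$
So (F2) holds.

\smallskip
\emph{Case 2: $u_\ell\le\eta$ in $B_{2T'}(x)$.} In the same way, (F3) holds.

\smallskip
\emph{Case 3: there are $q_\pm\in B_{2T'}(x)$ with $\pm u_\ell(q_\pm)>\eta$.} Then (S2) and (S3) fail, so (S1) holds in $B_{T/4}(x)$. By \eqref{smooth},
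\begin{equation}\label{weak}
\partial_eu_r(y)\ge-C\ell/r^2\quad\mbox{for }e\in\C(\alpha_j)\mbox{ and }r\in[\lambda',T/8].
\end{equation}

We improve this bound in the direction $\omega$. Let $z\in B_{T'}(x)$. The vector $z+10T'\omega-q_+$ has length at most $13T'$, and its component along $\omega$ is at least $7T'$. So its direction belongs to $\C(1/2)\subseteq\C(\alpha_j)$. Integrating (S1) along it, we get $u_\ell(z+10T'\omega)\ge\eta/2$. Similarly, $u_\ell(z-10T'\omega)\le-\eta/2$.

The function $\partial_\omega u_\ell+\ell/T^2$ is nonnegative in $B_{T/4}(x)$. We integrate it along the segments joining $z-10T'\omega$ to $z+10T'\omega$, and then over $z\in B_{T'}(x)\cap(x+\omega^\perp)$. It follows that its integral over $B_{11T'}(x)$ is at least $c(T')^{d-1}$. For $r\in[100T',200T']$ we have $\rho_r(y-\cdot)\ge c(T')^{-d}$ on this ball. Using \eqref{smooth} once more,
\begin{equation}\label{strict}
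\partial_\omega u_r(y)\ge c/T'\quad\mbox{for }r\in[100T',200T'].
\end{equation}

Let $e\in\C(\alpha_{j+1})$. Then $e-\omega/K$ is a positive multiple of an element of $\C(\alpha_j)$, of length at most $2$. We write $\partial_e=\partial_{e-\omega/K}+K^{-1}\partial_\omega$ and differentiate \eqref{Psi}. We use \eqref{weak} and \eqref{strict} for $r\le T/8$, and \eqref{smooth} for larger $r$. The result is
$$
\partial_e\Psi'(y)\ge cK^{-1}(T')^{-1-s}-C\ell(\lambda')^{-2-s}-CT^{-1-s}-(K')^{-10}(\lambda')^{-1-s}.
$$
By \eqref{ratios}, $T^{-1-s}\le K^{-2}(T')^{-1-s}$, so the third term is absorbed by the first. Moreover, $K^{-1}(T')^{-1-s}\ge(K')^{-3}(\lambda')^{-1-s}$ and $\ell/\lambda'=K^{-6}\le(K')^{-5}$. Therefore $\partial_e\Psi'(y)\ge(K')^{-4}(\lambda')^{-1-s}$, which is (F1).
\end{proof}

\subsection{From the field to the spins}

In this step we gain resolution, by comparing $\nu_\Psi$ with its translates along vectors much shorter than $\lambda$.

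\begin{lemma}\label{FtoS}
If $K_0$ is large, then $\PP(\FF_j\setminus\Sp_j)\le Ce^{-cK_j}$ for $1\le j<n$.
\end{lemma}

\begin{proof}
We drop the index $j$ and condition on a field $\Psi$ for which $\FF_j$ holds. Let $u_\ell$ and $\tilde u_\ell$ be the averages of two independent samples of $\nu_\Psi$. We show that, with probability at least $1-Ce^{-cK}$, each of (F1), (F2), (F3) at a point $x\in B_{R_{j+1}}$ implies the corresponding property among (S1), (S2), (S3).

Suppose that (F1) holds at $x$. Let $y\in B_{T/4}(x)$ and $e\in\C(\alpha_j)$, and choose $k\in\Z^d$ with
$$
|k-K^{-30}\lambda e|\le\sqrt d .
$$
By Lemma \ref{HS}, $\T_k\nu_\Psi$ is a Gibbs state for $I^\lambda$ and the field $\Psi(\cdot+k)$. Whenever (F1) holds along the segment from $z$ to $z+K^{-30}\lambda e$, the gradient bound and \eqref{large} give
$$
\Psi(z+k)-\Psi(z)\ge K^{-34}\lambda^{-s}-C\lambda^{-1-s}\ge K^{-35}\lambda^{-s}.
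$$
Thus, for the fields $\Psi$ and $\Psi(\cdot+k)$, every point of $B_{R_j}$ is either $(K/2,K^{-35})$-ordered or $K/2$-polarized. Furthermore, $y$ and $y+k$ are $(K/2,K^{-35})$-ordered. The balls of radius $K^{36}\lambda$ around these two points are contained in $B_{R_j}$.

We can therefore apply Proposition \ref{comp}(ii) at $y$ and at $y+k$, with $\eps=K^{-35}$ and $\delta=K^{-42}$. Note that $\delta\eps\ell^d\lambda^{-s}=K^{-77-9d}\lambda^{d-s}\ge K$ by \eqref{large}. With probability at least $1-Ce^{-cK}$, we obtain
$$
u_\ell(y)\le\tilde u_\ell(y+k)+K^{-42}\le u_\ell(y+2k)+2K^{-42}.
$$
Since $K^{-30}\lambda=K^{-21}\ell$, Taylor's formula and \eqref{smooth} give
$$
u_\ell(y+2k)-u_\ell(y)\le2K^{-21}\ell\,\partial_eu_\ell(y)+CK^{-42}+C/\ell .
$$
As $\ell\ge K^{42}$, it follows that $\partial_eu_\ell(y)\ge-CK^{-21}/\ell$.

We take a union bound over a net of the admissible pairs $(y,e)$, with mesh $K^{-21}\ell$ in $y$ and $K^{-21}$ in $e$. This net depends only on $\Psi$ and has at most $K^C$ elements. By \eqref{smooth}, the last inequality extends to all admissible pairs, with a larger constant. Since $\ell/T^2=K^{-20}/\ell$, we obtain (S1).

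Suppose that (F2) holds at $x$, and let $y\in B_{T/4}(x)$. The law of $-\sigma$ under $\nu_\Psi$ is a Gibbs state with field $-\Psi$. For the fields $-\Psi$ and $\Psi$, all the points of $B_{T/4}(y)$ are $(c_0K/4,c_0)$-ordered. Proposition \ref{comp}(ii), with $\delta=\eta$, gives
$$
\nu_\Psi\big(u_\ell(y)\le-\eta/2\big)^2\le\PP\big(-\tilde u_\ell(y)-u_\ell(y)\ge\eta\big)\le Ce^{-cK}.
$$
A union bound over a net yields (S2). The case of (F3) is symmetric.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{key}}

We start the iteration from \eqref{macro}. The numbers $a:=\ell_0/R$ and $\theta:=R\ell_0/T_0^2$ do not depend on $R$. Consider the set of $v\in\XX$ such that
$$
\partial_e(\rho_a*v)>-\theta/2\quad\mbox{in $B_{3/2}$, for all }e\in\C(\alpha).
$$
This set is open and contains every $v$ which satisfies \eqref{macro}. Moreover, $R\,(\nabla u_{\ell_0})(R\,\cdot)-\nabla(\rho_a*\sigma^R)\to0$ uniformly. So, for large $R$, if $\sigma^R$ belongs to this set, then (S1) holds with $j=0$ at every $x\in B_R$. Hence $\liminf\PP(\Sp_0)\ge p$. By Lemmas \ref{StoF} and \ref{FtoS}, we can fix $K_0$ so that, for all large $R$,
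\begin{equation}\label{good}
\PP(\FF_n)\ge\PP(\Sp_0)-C\sum_{j\ge0}e^{-cK_j}\ge p/2 .
\end{equation}

Fix $k\ne0$ with $\omega\cdot k\ge2\alpha|k|$, and a nondecreasing function $F$ of finitely many spins with $|F|\le1$. We drop the index $n$, and we claim that, uniformly on $\FF_n$,
\begin{equation}\label{last}
\nu_\Psi(F)\le\T_k\nu_\Psi(F)+o(1)\quad\mbox{as }R\to+\infty .
\end{equation}
Let $\Psi':=\Psi(\cdot+k)$. Since $k/|k|\in\C(\alpha_n)$ and $|k|\ge1$, every point at which (F1) holds is $(K/2,\eps)$-ordered, with $\eps:=K^{-4}/\lambda$. The other points of $B_{R/2}$ are $K/2$-polarized. By \eqref{large}, $K\lambda/\eps=K^5\lambda^2\le R/2$ for large $R$.

If (F1) holds at the origin, then \eqref{last} follows from Proposition \ref{comp}(i). Indeed, the error there is at most $R^C\exp(-cR^{2/(3N)})$.

Suppose that (F2) holds at the origin. Let $U:=B_{T/2}$ and $\zeta:=C_2|k|\lambda^{-1-s}$. On $U$ we have $\Psi\le\Psi'+\zeta$ and $\Psi'\ge c_0\lambda^{-s}$. By \eqref{resp2}, raising the field from $\Psi'$ to $\Psi'+\zeta$ increases each magnetization of $\nu^+_{U,\Psi'}$ by at most $\zeta\lambda^s/c_0=o(1)$. By (P1) and Corollary \ref{bulk},
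$$
\nu_\Psi(F)\le\nu^+_{U,\Psi'+\zeta}(F)\le\nu^+_{U,\Psi'}(F)+o(1)\le\nu^-_{U,\Psi'}(F)+o(1)\le\T_k\nu_\Psi(F)+o(1).
$$
If (F3) holds at the origin, we argue in the same way through $\nu^+_{U,\Psi}$, $\nu^-_{U,\Psi}$ and $\nu^-_{U,\Psi-\zeta}$. This proves \eqref{last}.

Finally, we integrate \eqref{last} over $\FF_n$, and we apply \eqref{indep} to $F$ and to $F\circ\T_k$. We find that
$$
\PP(\FF_n)\,\big(\mu(F)-\T_k\mu(F)\big)\le o(1).
$$
In view of \eqref{good}, $\mu(F)\le\T_k\mu(F)$. \qed

\section{Planelike states. Proofs of Theorems \ref{flat} and \ref{main} and of Corollary \ref{onedim}}\label{secend}

\begin{proof}[Proof of Theorem \ref{flat}]
If $\mu$ is $\mu^\pm$ or planelike, then the mean of any of its blow-downs is $\pm m$ or $m\sign(\omega\cdot x)$, respectively. Since $|v|\le m$, the function $v$ almost surely equals its mean, and the blow-down is flat.

Conversely, let $\mu$ be a pure state different from $\mu^\pm$, with a flat blow-down $P$. By (P4), $\mu$ is not translation invariant.

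Suppose that, with positive probability, $v$ is constant in a neighborhood of the origin. Then, for some $r>0$, Proposition \ref{key} applies to every $\omega$. It gives $\mu\preceq\T_k\mu$ for all $k$. Using this for both $k$ and $-k$, we see that $\mu$ is translation invariant, a contradiction. So, almost surely, $v(x)=m\sign(\nu\cdot x)$ for a random unit vector $\nu$.

Let $\omega$ belong to the support of the law of $\nu$. For every $\alpha\in(0,1/4]$ we have $|\nu-\omega|\le\alpha$ with positive probability, and on this event \eqref{macro} holds. Since $\alpha$ is arbitrary, Proposition \ref{key} gives \eqref{birk}.

If the support contained a second point $\omega'$, we would have $\T_k\mu=\mu$ for all the lattice vectors in the nonempty open cone $\{\omega\cdot k>0>\omega'\cdot k\}$. These vectors generate $\Z^d$, and we would reach the same contradiction. Hence $\nu=\omega$ almost surely.

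It follows that the functions $y\mapsto\mu(\sigma^R(y))$ converge weakly-$*$ to $m\sign(\omega\cdot y)$ along the sequence which defines $P$. Since $|\mu(\sigma_x)|\le m$, we get $\sup_x\mu(\sigma_x)=m$ and $\inf_x\mu(\sigma_x)=-m$. By \eqref{birk}, $\mu(\sigma_x)\to\pm m$ as $\omega\cdot x\to\pm\infty$. Since $\mu^-\preceq\T_k\mu\preceq\mu^+$, property (P1) now gives \eqref{limits}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu$ be a pure state and let $P$ be any of its blow-downs. By Theorem \ref{blow} and \eqref{B}, $P$ is flat, and Theorem \ref{flat} applies. The last assertion follows from the results of \cite{CV13} and \cite{T26} recalled after \eqref{B}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{onedim}]
The map $k\mapsto\omega\cdot k$ is injective and has dense image in $\R$. By \eqref{birk}, the states $\T_k\mu$ have monotone limits $\mu_{t-}\preceq\mu_{t+}$ as $\omega\cdot k$ tends to $t$ from the left and from the right. These limits are Gibbs states. Let $f$ be a nondecreasing function on $\R$ with $f(\omega\cdot x)=\mu(\sigma_x)$. Then $\mu_{t+}(\sigma_x)-\mu_{t-}(\sigma_x)$ is the jump of $f$ at $t+\omega\cdot x$. These points are all distinct, so
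$$
\sum_{x\in\Z^d}\big(\mu_{t+}(\sigma_x)-\mu_{t-}(\sigma_x)\big)\le2m .
$$
In a monotone coupling of $\mu_{t-}$ and $\mu_{t+}$, the two configurations therefore differ at finitely many sites. So the two states agree on tail events, and they coincide by (P3). Their common value $\mu_t$ is nondecreasing and continuous in $t$, and it equals $\T_k\mu$ when $t=\omega\cdot k$.
\end{proof}

\section*{Conclusions}

For the Ising ferromagnet with couplings $|x-y|^{-d-s}$, at all positive temperatures below the critical one, we have established that:
\begin{itemize}
\item the macroscopic interfaces of arbitrary Gibbs states are nonlocal minimal surfaces,
\item in a pure state, macroscopic flatness forces stochastic monotonicity on the lattice and confines the interface to a strip,
\item whenever the nonlocal Bernstein property holds, every Gibbs state is a mixture of the two homogeneous phases and of planelike states.
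\end{itemize}

\begin{thebibliography}{CELR18}

\bibitem[AGP26]{AGP26} A. Adhikari, R. Gheissari, R. Peled, \emph{On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces}, arXiv:2609.01499.

\bibitem[A80]{A80} M. Aizenman, \emph{Translation invariance and instability of phase coexistence in the two-dimensional Ising system}, Comm. Math. Phys. 73 (1980).

\bibitem[BB19]{BB19} R. Bauerschmidt, T. Bodineau, \emph{A very simple proof of the LSI for high temperature spin systems}, J. Funct. Anal. 276 (2019).

\bibitem[vB75]{vB75} H. van Beijeren, \emph{Interface sharpness in the Ising system}, Comm. Math. Phys. 40 (1975).

\bibitem[B06]{B06} T. Bodineau, \emph{Translation invariant Gibbs states for the Ising model}, Probab. Theory Related Fields 135 (2006).

\bibitem[C89]{C89} L. Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries. II. Flat free boundaries are Lipschitz}, Comm. Pure Appl. Math. 42 (1989).

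\bibitem[CdlL05]{CdlL05} L. Caffarelli, R. de la Llave, \emph{Interfaces of ground states in Ising models with periodic coefficients}, J. Stat. Phys. 118 (2005).

\bibitem[CRS10]{CRS10} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010).

\bibitem[CV13]{CV13} L. Caffarelli, E. Valdinoci, \emph{Regularity properties of nonlocal minimal surfaces via limiting arguments}, Adv. Math. 248 (2013).

\bibitem[CMR98]{CMR98} L. Chayes, J. Machta, O. Redner, \emph{Graphical representations for Ising systems in external fields}, J. Stat. Phys. 93 (1998).

\bibitem[CELR18]{CELR18} L. Coquille, A. C. D. van Enter, A. Le Ny, W. M. Ruszel, \emph{Absence of Dobrushin states for 2d long-range Ising models}, J. Stat. Phys. 172 (2018).

\bibitem[CDV17]{CDV17} M. Cozzi, S. Dipierro, E. Valdinoci, \emph{Planelike interfaces in long-range Ising models and connections with nonlocal minimal surfaces}, J. Stat. Phys. 167 (2017).

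\bibitem[DSV26]{DSV26} S. Dipierro, R. Sabbatini, E. Valdinoci, \emph{Geometry of ground states in the long-range Ising model}, arXiv:2611.30604.

\bibitem[DSV20]{DSV20} S. Dipierro, J. Serra, E. Valdinoci, \emph{Improvement of flatness for nonlocal phase transitions}, Amer. J. Math. 142 (2020).

\bibitem[D72]{D72} R. L. Dobrushin, \emph{Gibbs state describing coexistence of phases for a three-dimensional Ising model}, Theory Probab. Appl. 17 (1972).

\bibitem[EM22]{EM22} A. El Alaoui, A. Montanari, \emph{An information-theoretic view of stochastic localization}, IEEE Trans. Inform. Theory 68 (2022).

\bibitem[FV17]{FV17} S. Friedli, Y. Velenik, \emph{Statistical mechanics of lattice systems}, Cambridge University Press, 2017.

\bibitem[G11]{G11} H.-O. Georgii, \emph{Gibbs measures and phase transitions}, 2nd ed., De Gruyter, 2011.

\bibitem[Gi70]{Gi70} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. 16 (1970).

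\bibitem[H81]{H81} Y. Higuchi, \emph{On the absence of non-translation invariant Gibbs states for the two-dimensional Ising model}, in Random fields (Esztergom, 1979), North-Holland, 1981.

\bibitem[JL26]{JL26} J. Jiang, S. Lang, \emph{No roughening transition for the Ising model on $\Z^d$ with $d\ge4$}, arXiv:2611.27805.

\bibitem[LL26]{LL26} B. Laslier, E. Lubetzky, \emph{GFF for 3D Ising interfaces in three moves of Tetris}, arXiv:2611.16943.

\bibitem[L74]{L74} J. L. Lebowitz, \emph{GHS and other inequalities}, Comm. Math. Phys. 35 (1974).

\bibitem[Lo18]{Lo18} L. Lombardini, \emph{Approximation of sets of finite fractional perimeter by smooth sets and comparison of local and global $s$-minimal surfaces}, Interfaces Free Bound. 20 (2018).

\bibitem[NP26]{NP26} M. Novaga, E. Paolini, \emph{Fractional minimality of the Simons cone for $s$ close to $1$}, arXiv:2611.32338.

\bibitem[O20]{O20} S. Ott, \emph{Weak mixing and analyticity of the pressure in the Ising model}, Comm. Math. Phys. 377 (2020).

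\bibitem[P26]{P26} G. Palatucci, \emph{A singular Lawson cone minimizing the fractional perimeter in dimension seven}, arXiv:2611.33496.

\bibitem[R20]{R20} A. Raoufi, \emph{Translation-invariant Gibbs states of the Ising model: general setting}, Ann. Probab. 48 (2020); arXiv:1710.07608.

\bibitem[S09]{S09} O. Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. 169 (2009).

\bibitem[Sh05]{Sh05} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).

\bibitem[T26]{T26} R. Tsiamis, \emph{Stable $s$-minimal cones in $\R^3$ are flat for $s$ close to zero}, arXiv:2608.21340.

\end{thebibliography}

\end{document}
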